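\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\hh}{\hat{h}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newenvironment{Rem}{\par\medskip\noindent{\bf Remark.}}{\par\medskip}
\numberwithin{equation}{section}

\begin{document}
\title[Integral points, ranks and places]{Integral points on elliptic curves in terms of the rank and the number of places}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G05; Secondary 11J68, 52C17.}

\begin{abstract}
We bound the number of $S$-integral points on an elliptic curve of rank $r$ over any number field by $C_\epsilon^{\#S}(\sqrt{2e/\pi}+\epsilon)^r$, and also by $(C\,\#S)^{r/2+4}$. Here $S$ contains the infinite places and the primes dividing the discriminant; the constants depend on neither the curve nor the field. The first bound lowers the base in a theorem of Helfgott and Venkatesh and removes its dependence on the height and on the degree. The second replaces exponential growth in $\#S$ by polynomial growth.
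\end{abstract}
\maketitle

\section{Introduction}
We prove two unconditional bounds for the number of $S$-integral points on an elliptic curve. Each involves only the rank and the number of places in $S$. The method combines the repulsion of integral points with a packing bound that holds on average, and with a form of Roth's theorem in which the targets move.

\subsection{Ranks and places}
Let $E$ be an elliptic curve of rank $r$ over a number field $K$ of degree $d$, given by an integral Weierstrass equation. Let $S$ be a set of $s$ places, containing the infinite places and the primes that divide the discriminant. Write $E(K,S)$ for the set of $S$-integral points.

The main theorem of Helfgott and Venkatesh (\cite{HV}, Thm.\ 3.8) states that, for $0\le t\le1$ and $h_0\ge 1$, the number of points of $E(K,S)$ of canonical height at most $h_0$ is
\begin{equation}\label{eq:HV}
O_{\epsilon,d}\Bigl(C^s\epsilon^{-2(s+d)}s^d(1+\log h_0)^2\,e^{tdh_0+(\beta(t)+\epsilon)r}\Bigr).
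\end{equation}
The function $\beta$ is recalled in (\ref{eq:beta}); one has $\beta(0)=0.2782\dotsc$. Put
\[\beta_0=\tfrac12\log(2e/\pi)=0.27420\dotsc.\]
We show (Thm.\ \ref{thm:main}) that (\ref{eq:HV}) may be replaced, for every $t$, by
\[C_\epsilon^s\,e^{tdh_0+(\min(\beta(t),\beta_0)+\epsilon)r},\]
where $C_\epsilon$ depends on $\epsilon$ alone. At $t=0$ the height disappears, and we obtain
\begin{equation}\label{eq:first}
\#E(K,S)\le C_\epsilon^s\,e^{(\beta_0+\epsilon)r}.
\end{equation}

We also show (Thm.\ \ref{thm:places}) that, with $C$ absolute,
\begin{equation}\label{eq:second}
\#E(K,S)\le C^{r+1}s^4\Bigl(1+\frac{s}{r+1}\Bigr)^{r/2}.
\end{equation}
Thus, for curves of given rank, the number of integral points is polynomial in the number of places. This includes the places of bad reduction and the infinite places. Some positive power of $s$ is needed. All our constants are effective.

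It follows from (\ref{eq:first}) that an elliptic curve over $\Q$ of discriminant $\Delta$ has $O(|\Delta|^{0.1102})$ integral points, and that there are $O(N^{0.1595})$ elliptic curves over $\Q$ of conductor $N$.

The gain in the exponent of $r$ is small. One would like to have (\ref{eq:first}) with $0$ in place of $\beta_0$, and we have not been able to prove this; see \S\ref{sec:beyond}.

\subsection{Sums, scales and blocks}
In \cite{HV}, the integral points of height about $h$ are cut into slices in which every difference $P-Q$ has height at least about $h$. A slice is then essentially a kissing configuration. We observe that the same lower bound can be arranged for all short signed sums of points of a slice $X$, provided that the signs add up to $0$ or $\pm1$. Two consecutive iterated sumsets of $X$ therefore form a sphere packing, and they can be chosen so that the \emph{average} ball has almost $\#X$ near neighbours. Averages obey a better bound than single kissing configurations are known to obey. This accounts for $\beta_0$.

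To remove $h_0$, we must bound the number of scales at which integral points occur. Siegel's argument treats one coset of $\ell E(K)$ at a time. This costs a factor $\ell^r$, which would ruin the exponent. We treat all cosets together. The algebraic number being approximated then varies from point to point, but it stays in a single field of degree $\ell^{O(r)}$, and Roth's method needs only as many variables as the logarithm of that degree. The number of scales turns out to be polynomial in $r$ and $s$.

For (\ref{eq:second}), we slice at a block of only $r+1$ places. The repulsion so obtained is weaker by a factor of about $s/(r+1)$. The other places are controlled on average over pairs of points, at no cost in slicing.

\subsection{Relation to other work}
Bounds free of the height were given by Silverman \cite{Si1}, Gross and Silverman \cite{GS}, and Hindry and Silverman \cite{HS}. Their bases are large, and the rank in the exponent is multiplied by a factor growing with the number of primes in the denominator of $j$, or with the Szpiro ratio. Over $\Q$, Helfgott and Venkatesh eliminate $h_0$ by linear forms in logarithms, at the price of a factor $(\log|\Delta|+\log\max_{p\in S}p)^2$ (\cite{HV}, Cor.\ 3.11). See \cite{Al} for averages and \cite{Am} for recent work on the conjectures of Lang and Schmidt.

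The constant $\beta_0$ is not ours. It comes from OpenAI's determination (\cite{O1}, Ch.\ 1) of the exponential rate of the Cohn--Elkies bound \cite{CE}. Kominers deduced that the average contact degree of a packing of congruent balls in $\R^r$ is at most $e^{(\beta_0+o(1))r}$; see \cite{Sa}, Remark 1.4. We need near contacts as well, and so we include a proof, which follows the construction in \cite{O1}. What is new is that such a bound applies to integral points. Inserting the improved bounds for spherical codes of \cite{O1}, Ch.\ 2, into the argument of \cite{HV} does not give $\beta_0$: the exact rate of the Delsarte bound at $60^\circ$ is $0.27490\dotsc$ \cite{Sa}.

Roth's theorem with several targets, and with logarithmic dependence on the degree, is found in \cite{BvP}; see also \cite{Vo}. The averaging of local heights in \S\ref{subs:places} is an idea of Hindry and Silverman \cite{HS}. David \cite{Da} gave a bound, polynomial in the number of bad places, for the number of points of small height. Places are traded against rank, for the unit equation, in \cite{BMP}.

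A proof of Vojta's conjecture has just been announced \cite{O2}, and the bound $O(|\mathrm{disc}|^\epsilon)$ for torsion in class groups has been reported (\cite{TK}, Remark 7.2). We use neither. The latter would supersede \S\ref{sec:Q}. The former leads, for fixed $K$ and $S$, to bounds that do not involve the rank (cf.\ \cite{Ab}). We do not see how either would give constants independent of $K$, or polynomial growth in $s$.

\section{Notation and preliminaries}
\subsection{Places and heights}
For a place $v$ of $K$, let $d_v$ be the local degree and put $n_v=d_v/d$. Let $\gamma_v$ be $1$ if $v$ is infinite and $0$ otherwise. The absolute value $|\cdot|_v$ extends the usual one on $\Q$; we fix an extension of it to $\overline K$. We write $h(\cdot)$ for the absolute logarithmic height. Implied constants are absolute unless we say otherwise.

\subsection{Elliptic curves}
We keep $E$, $S$ and $s$ as in the introduction. Note that $d\le2s$. Let $j$ be the $j$-invariant of $E$, and set
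\[J_v=\log^+|j|_v,\qquad J=1+h(j)=\sum_{v\in S}n_v(J_v+\gamma_v).\]
Throughout, $\Gamma$ is a subgroup of $E(K)$ of rank $r$, and $\Gamma_S=\Gamma\cap E(K,S)$. The introduction concerns $\Gamma=E(K)$. The group $\Gamma$ is generated by $r+2$ elements. We identify $\Gamma\otimes\R$ with $\R^r$ in such a way that the canonical height $\hh$ is the square of the norm.

The local heights $\lambda_v$ are normalized as in \cite{Si2}, Ch.\ VI; they do not depend on the model. For $v\notin S$ we have $\lambda_v(P)=\frac12\log^+|x(P)|_v$. Hence, for $P\ne O$ in $E(K)$,
\begin{equation}\label{eq:basic}
\hh(P)\ge\sum_{v\in S}n_v\lambda_v(P),\qquad\text{with equality if $P\in E(K,S)$.}
\end{equation}
We shall use two standard identities, valid whenever no argument is $O$:
\begin{gather}
\lambda_v(P+Q)+\lambda_v(P-Q)=2\lambda_v(P)+2\lambda_v(Q)-\log|x(P)-x(Q)|_v+\tfrac16\log|\Delta|_v,\label{eq:par}\\
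\sum_{T\in E[\ell]}\lambda_v(Q+T)=\lambda_v(\ell Q)+\log|\ell|_v+\sum_{T\in E[\ell],\,T\ne O}\lambda_v(T).\label{eq:dist}
\end{gather}
(The two sides of (\ref{eq:dist}) are N\'eron functions for the same divisor, and their difference tends to $0$ as $Q\to O$.)

Let $B_2$ be the function on $\R/\Z$ that equals $x^2-x+\frac16$ on $[0,1]$. It is even and $1$-Lipschitz, its Fourier coefficients are non-negative, and $-\frac1{12}\le B_2\le B_2(0)=\frac16$.

\section{Counting integral points}
\subsection{Repulsion for short sums}
We first separate a local height into a part that measures closeness to the origin and a part that factors through a circle.

\begin{lem}\label{lem:local}
For every place $v$ there are a homomorphism $\theta_v:E(\overline{K_v})\to\R/\Z$ and an even function $i_v:E(\overline{K_v})\to[0,\infty]$ such that
\begin{gather}
\bigl|\lambda_v(P)-i_v(P)-\tfrac12B_2(\theta_v(P))J_v\bigr|\le c\gamma_v\qquad(P\ne O),\label{eq:loc1}\\
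i_v(P_1+\dots+P_l)\ge\min_a i_v(P_a)-\gamma_v\log l.\label{eq:loc2}
\end{gather}
Here $c\ge1$ is an absolute constant.
\end{lem}
\begin{proof}
We use the formulae of \cite{Si2}, Thms.\ VI.3.4, VI.4.1 and VI.4.2, and set $i_v(O)=\infty$. If $v$ is finite and $J_v=0$, take $\theta_v=0$ and $i_v=\lambda_v$. This is $\frac12\log^+|x|_v$ on a model with good reduction. If $v$ is finite and $J_v>0$, represent $P$ on the Tate curve by $u$ with $|q|_v<|u|_v\le1$. Take $\theta_v=\log|u|_v/\log|q|_v$ and $i_v=-\log|1-u|_v$. In both cases (\ref{eq:loc1}) is the formula for $\lambda_v$, and the sets $\{i_v\ge a\}$ are subgroups.

If $v$ is infinite, write $E(\C)=\C/L$, where $L=\Z+\tau\Z$ and $\tau$ is in the usual fundamental domain. Then $J_v=2\pi\Im\tau+O(1)$. Take $\theta_v(z)=\Im z/\Im\tau$ and $i_v(z)=\log^+(1/\operatorname{dist}(z,L))$, so that (\ref{eq:loc2}) is the triangle inequality. For (\ref{eq:loc1}) we may assume that $|\Re z|\le\frac12$ and $0\le\Im z\le\frac12\Im\tau$. Then
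\[\lambda_v(z)=\pi\Im\tau\cdot B_2(\theta_v(z))-\log|1-e^{2\pi iz}|+O(1),\]
and $|1-e^{2\pi iz}|\asymp\min(1,\operatorname{dist}(z,L))$.
\end{proof}

\begin{lem}\label{lem:cut}
Let $v$ be infinite and $a,T\ge0$. The set $\{P\in E(K_v):i_v(P)\ge a\}$ can be cut into $O((1+J_v)e^{d_vT})$ pieces, in each of which $i_v(P-Q)\ge a+T$.
\end{lem}
\begin{proof}
We need pieces of diameter at most $e^{-a-T}$. If $v$ is complex, the set is the whole torus (for $a=0$) or the image of a disc of radius $e^{-a}$, and the claim is clear.

If $v$ is real, conjugation acts on $\C$ as a reflection $\sigma$ preserving $L$. One of $1+\sigma(1)$, $\tau+\sigma(\tau)$ is a non-zero period on its axis. Thus $E(K_v)$ consists of one or two closed geodesics of length at most $2|\tau|\ll1+J_v$. They lift to parallel lines at distance $\gg\Im\tau/|\tau|\gg1$ from each other, and so a disc of radius at most $1$ meets $O(1)$ of these lines. The claim follows.
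\end{proof}

The next proposition extends \cite{HV}, Prop.\ 3.4, from differences to longer sums.

\begin{prop}\label{prop:slice}
Let $0<\epsilon\le\frac1{20}$ and $k\ge1$. There are $A$ and $C$, depending only on $\epsilon$ and $k$, such that the following hold with $h_1=\max(A,J/100)$.
\begin{enumerate}
\item[(a)] At most $C^s$ points of $E(K)$ have $\hh\le h_1$.
\item[(b)] Let $h\ge h_1$. The points of $E(K,S)$ with $e^{-\epsilon}h<\hh\le h$ can be cut into at most $C^s$ slices with the following property. If $U=\pm P_1\pm\dots\pm P_l\ne O$, where $l\le2k$, the $P_a$ lie in one slice, and the signs add up to $0$ or $\pm1$, then $\hh(U)\ge(1-4\epsilon)h$.
\item[(c)] For $T\ge0$, each slice can be cut into at most $C^se^{d(T+\epsilon h)}$ pieces, in each of which distinct points satisfy $\hh(P-Q)\ge(1-4\epsilon)h+T$.
\end{enumerate}
\end{prop}
\begin{proof}
Take $A=(2c+\log2k)/\epsilon$. We shall use the inequality $\sum_{v|\infty}J_v\le dJ$.

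(a) It is enough to cut $E(K)$ into $C^s$ parts in which distinct points satisfy $\hh(P-Q)>4h_1$. If $J\ge100A$, we confine each $\theta_v$, $v\in S$, to an arc of length $\frac1{100}$. Since $\frac12(\frac16-\frac1{100})>\frac1{13}$, (\ref{eq:basic}) and (\ref{eq:loc1}) give
\[\hh(P-Q)\ge(J-1)/13-c>J/25=4h_1.\]
If $J<100A$, we apply Lem.\ \ref{lem:cut} at every infinite place, with $a=0$ and $T=10A$. This gives $O(1)^se^{110Ad}\le C^s$ parts, and in each of them
\[\hh(P-Q)\ge10A-J/24-c>4A=4h_1.\]

(b) For the points in question, $\sum_{v\in S}n_vi_v(P)\le h+J/24+c\le7h$. Hence the non-negative integers $m_v=\lfloor sn_vi_v(P)/(\epsilon h)\rfloor$, $v\in S$, have sum at most $7s/\epsilon$, and there are $O_\epsilon(1)^s$ possibilities for them. A slice is defined by fixing every $m_v$ and confining every $\theta_v$ to an arc of length $\epsilon/(100k)$.

Let $P$ be a point of the slice. By (\ref{eq:loc2}),
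\begin{equation}\label{eq:iU}
n_vi_v(U)\ge m_v\epsilon h/s-n_v\gamma_v\log2k\ge n_vi_v(P)-\epsilon h/s-n_v\gamma_v\log2k.
\end{equation}
Moreover, $\theta_v(U)$ is within $\epsilon/50$ of $0$ or of $\pm\theta_v(P)$. As $B_2$ is even and largest at $0$, we get $B_2(\theta_v(U))\ge B_2(\theta_v(P))-\epsilon/50$. Summing over $S$ and using (\ref{eq:basic}), we obtain
\[\hh(U)\ge\hh(P)-\epsilon h-\epsilon J/100-\log2k-2c\ge(1-4\epsilon)h.\]

(c) Apply Lem.\ \ref{lem:cut} at each infinite place, with $a=m_v\epsilon h/(sn_v)$. For $U=P-Q$, this adds $n_v\gamma_vT$ to the lower bound (\ref{eq:iU}), and so it adds $T$ to the lower bound for $\hh(U)$. The number of pieces is as claimed, since $1+J_v\le(100/\epsilon)e^{\epsilon J_v/100}$ and $\sum_{v|\infty}J_v\le100dh$.
\end{proof}

\subsection{Packing on average}
As we explained in the introduction, the following is a variant of a result of Kominers. The auxiliary function is obtained, as in \cite{O1}, by perturbing the Mellin transform of a Gaussian. We work in a dimension slightly larger than $r$; this makes the sign of the Fourier transform near the origin irrelevant.

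\begin{prop}\label{prop:pack}
Let $0<\epsilon\le\frac12$. Let $Y\subset\R^r$ be a finite set whose points are at distance at least $1$ from each other. The number of pairs $(y,y')\in Y^2$ with $0<|y-y'|^2\le e^\epsilon$ is $O_\epsilon(e^{(\beta_0+3\epsilon)r}\,\#Y)$.
\end{prop}
\begin{proof}
In this proof, constants may depend on $\epsilon$. For bounded $r$ the claim follows by comparing volumes, so we let $r\to\infty$. Put $n=\lceil(1+\epsilon)r\rceil$, $a=n/2$ and $u_*=\log(2/\pi)=2\beta_0-1$.

\emph{The phase.} Let $0<\delta<1$, $\eta=\delta^2/4$ and $Z\ge1$. Let $w$ be the signed measure on $(0,\infty)$ that consists of an atom of mass $e^{-\eta Z/2}$ at $Z$ and of the density $-(1-\delta)x^{-2}(1+e^x)^{-1}$ on $[\delta,1/\delta]$. Set
\[g(z)=\int\bigl(e^{-zx}+e^{(z-1)x}-1-e^{-x}\bigr)\,dw(x),\qquad\Psi(z)=z\log z-z+g(z).\]
Then $g(z)=g(1-z)$, $g(0)=0$ and $\Psi(1)=-1$. We have $\Psi'(1)=\int x(1-e^{-x})\,dw$. By Frullani's integral and Wallis's product,
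\[\int_0^\infty\frac{1-e^{-x}}{x(1+e^x)}\,dx=\sum_{k\ge1}(-1)^{k-1}\log\frac{k+1}k=\log\frac\pi2.\]
As $Z\to\infty$, the contribution of the atom to $\Psi'(1)$ tends to $0$, while its contribution to $\Psi'(1+\eta)$ tends to $\infty$. We can therefore fix $\delta$ and then $Z$, in terms of $\epsilon$, so that
\[|\Psi'(1)-u_*|<\epsilon,\qquad u_2:=\Psi'(1+\eta)\ge20/\eta.\]
The integrand defining $g(z)$ is non-negative for $z\ge1$, and the atom contributes at most $1$ at $z=1+\eta/2$. Hence $\Psi(1+\eta/2)\le1$.

Let $0<\sigma\le1+\eta$ and $y\in\R$. Then
\[\Psi(\sigma)-\Re\Psi(\sigma+iy)=\int_0^\infty(1-\cos xy)\,e^{-\sigma x}\Bigl(\frac{dx}{x^2}+(1+e^{(2\sigma-1)x})\,dw(x)\Bigr).\]
For $x\le1/\delta$ we have $(1-\delta)(1+e^{(2\sigma-1)x})/(1+e^x)\le(1-\delta)e^{2\eta/\delta}\le e^{-\delta/2}$. Therefore
\begin{equation}\label{eq:damp}
\Psi(\sigma)-\Re\Psi(\sigma+iy)\gg\int_0^\infty(1-\cos xy)e^{-2x}\frac{dx}{x^2}\gg\min(y^2,|y|).
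\end{equation}
In particular $\Psi''>0$ on $(0,1+\eta]$, and $\Psi'$ increases there from $-\infty$ to $u_2$. Put
\[u_0=-(2/\epsilon)(4\|w\|+6),\qquad u_1=u_*+\epsilon,\]
where $\|w\|$ is the total variation. Define $\sigma_0>0$ by $\Psi'(\sigma_0)=u_0$.

\emph{The auxiliary function.} We can write $ag(z)=\int\rho^{-az}dm_0(\rho)$, where $m_0$ is a compactly supported signed measure on $(0,\infty)$ with $\int\rho^{-a}d|m_0|\le4a\|w\|$. Let $m$ be its exponential under multiplicative convolution. Then $e^{ag(z)}=\int\rho^{-az}dm(\rho)$, every real power of $\rho$ is $|m|$-integrable, and $\int\rho^{-a}d|m|\le e^{4a\|w\|}$. On $\R^n$, consider the Fourier pair
\[f(\xi)=\int\Bigl(1-\frac{\pi\rho|\xi|^2}a\Bigr)e^{-\pi\rho|\xi|^2}dm(\rho),\qquad
\hat f(\xi)=\int\rho^{-a}\,\frac{\pi|\xi|^2}{a\rho}\,e^{-\pi|\xi|^2/\rho}dm(\rho).\]
Both functions are real, continuous and integrable. We have $f(0)=1$ and $|\hat f|\le e^{4a\|w\|}$.

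Write $\pi|\xi|^2=ae^u$. By Mellin inversion, for $\sigma>0$,
\[f(\xi)=\frac a{2\pi i}\int_{\Re z=\sigma}(1-z)\,\Gamma(az)a^{-az}e^{a(g(z)-uz)}dz,\]
and $\hat f(\xi)$ is the same integral with $z$ in place of the factor $1-z$. (Here $\Gamma$ is the gamma function.) For $\Re z\ge\sigma_0$, Stirling's formula gives
\[\Gamma(az)a^{-az}=(1+O(1/a))\,(2\pi/az)^{1/2}e^{a(z\log z-z)}.\]
Taking $\sigma=1+\eta/2$ and using (\ref{eq:damp}), we find that
\begin{equation}\label{eq:tail}
|f(\xi)|+|\hat f(\xi)|\ll e^{a(1-(1+\eta/2)u)}.
\end{equation}

If $u_0\le u\le u_2$, we take instead the $\sigma\in[\sigma_0,1+\eta]$ with $\Psi'(\sigma)=u$. By (\ref{eq:damp}), the range $|\Im z|>a^{-2/5}$ is negligible. In the remaining range we expand $\Psi$ to second order. We obtain, uniformly in $u$,
\[f(\xi)=(1-\sigma+o(1))W,\qquad\hat f(\xi)=(\sigma+o(1))W,\qquad W=\frac{e^{a(\Psi(\sigma)-\sigma u)}}{\sqrt{\sigma\Psi''(\sigma)}}.\]
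Thus $\hat f>0$ for $u_0\le u\le u_2$. Since $u_1>\Psi'(1)$, we also have $f<0$ for $u_1\le u\le u_2$. For $u_1\le u\le u_1+\epsilon$, convexity gives
\[\Psi(\sigma)-\sigma u\ge-1-u-(\sigma-1)(u-\Psi'(1))\ge-2\beta_0-3\epsilon,\]
and so
\begin{equation}\label{eq:shell}
-f(\xi)\gg e^{-a(2\beta_0+3\epsilon)}\qquad(u_1\le u\le u_1+\epsilon).
\end{equation}

\emph{Conclusion.} Place $Y$ in $\R^r\subset\R^n$, and rescale it so that distance $1$ corresponds to $u=u_1$. Define
\[\mu=\frac1{\#Y}\sum_{y,y'\in Y}\delta_{y-y'},\qquad d\nu=\frac1{\#Y}\Bigl|\sum_{y\in Y}e^{2\pi i\langle y,\xi\rangle}\Bigr|^2d\xi,\]
so that $\int\phi\,d\mu=\int\hat\phi\,d\nu$. Let $\mathcal B_u$ be the ball $\pi|\xi|^2\le ae^u$. Comparing volumes in $\R^r$, we get $\mu(\mathcal B_u)\le5^r\max(1,e^{ur/2})$. The function $\exp(a-\pi e^{-u}|\xi|^2)$ is at least $1$ on $\mathcal B_u$. Hence
\begin{align*}
\nu(\mathcal B_u)&\le e^{a+au}\int e^{-\pi e^u|\xi|^2}d\mu(\xi)
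=e^{a+au}\int_0^\infty e^{-x}\mu(\mathcal B_{\log(x/a)-u})\,dx\\
&\le2e^{5a}\max\bigl(e^{au},e^{(a-r/2)u}\bigr),
\end{align*}
where we have used $\int_0^\infty e^{-x}\max(1,x/a)^a\,dx\le2$.

Since $a-r/2\ge\epsilon a/2$, our choice of $u_0$ gives $\int_{\mathcal B_{u_0}}|\hat f|\,d\nu\le2e^{-a}$. By (\ref{eq:tail}), the region $u>u_2$ contributes
\[\ll\sum_{l\ge0}e^{a(7-\eta(u_2+l)/2)}=o(1)\]
to each of $\int|f|\,d\mu$ and $\int|\hat f|\,d\nu$. The only mass of $\mu$ in $u<u_1$ is a unit mass at the origin. Therefore
\[1+\int_{u_1\le u\le u_2}f\,d\mu=\int\hat f\,d\nu+o(1)\ge-o(1).\]
By (\ref{eq:shell}), the shell $u_1\le u\le u_1+\epsilon$ has $\mu$-measure $\ll e^{a(2\beta_0+3\epsilon)}\ll e^{(\beta_0+3\epsilon)r}$.
\end{proof}

We can now turn a slice into a packing.

\begin{lem}\label{lem:sumset}
Let $0<\epsilon\le\frac1{20}$, and let $k$ be an integer with $(4k)^{1/k}\le e^\epsilon$. Let $X\subset\Gamma$ be contained in one of the slices of Prop.\ \ref{prop:slice}(b). Then $\#X\ll_\epsilon e^{(\beta_0+16\epsilon)r}$.
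\end{lem}
\begin{proof}
We may assume that $X$ is not empty. Let $X_0=\{O\}$ and $X_{l+1}=X_l+X$. For $l<k$, the difference of two distinct points of $X_l\cup X_{l+1}$ is a sum as in Prop.\ \ref{prop:slice}(b). Hence $X_l\cup X_{l+1}$ injects into $\R^r$, with squared distances at least $(1-4\epsilon)h$.

The set $X_k$ lies in a ball of radius $k\sqrt h$, and so $\#X_k\le(4k)^r$. Consequently there is an $l<k$ with $\#X_{l+1}\le e^{\epsilon r}\#X_l$. Let $Y=X_l\cup X_{l+1}$. The pairs $(y,y+P)$, with $y\in X_l$ and $P\in X$, are all different. Their squared distances are positive and at most $h\le e^{5\epsilon}(1-4\epsilon)h$. By Prop.\ \ref{prop:pack}, applied with $5\epsilon$,
\[\#X_l\cdot\#X\ll_\epsilon e^{(\beta_0+15\epsilon)r}\,\#Y\le2e^{(\beta_0+16\epsilon)r}\,\#X_l.\qedhere\]
\end{proof}

\subsection{The number of scales}
We need two classical tools. In both, $h_2$ denotes the absolute logarithmic projective height of a vector of coefficients, taken with the Euclidean norm at the infinite places.

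The first is Siegel's lemma, in the form due to Bombieri and Vaaler (\cite{BG}, \S2.9). Take a set of at most $N/2$ linear forms in $N$ variables over $\overline K$, closed under conjugation over $K$, each with $h_2\le H$. They have a common zero $G\ne0$ in $K^N$ with $h_2(G)\le H+O_K(\log N)$.

The second is Evertse's version of Roth's lemma (\cite{Ev}, Thm.\ 3). Let $m\ge 2$, and let $G\ne0$ be a polynomial over $\overline\Q$ in $m$ variables, of degree at most $d_i$ in the $i$th. Its \emph{index} at a point is the least value of $\sum k_i/d_i$ over the partial derivatives $\partial^kG$ that do not vanish there. Suppose that
\[d_i/d_{i+1}\ge2m^3\quad(i<m),\qquad d_ih(x_i)>(3m^3)^m(d_1+\dots+d_m+h_2(G))\quad(i\le m).\]
Then the index of $G$ at $(x_1,\dots,x_m)$ is less than $1$.

\begin{lem}\label{lem:roth}
Let $v$ be a place of $K$ and $F/K$ a finite extension. Let $m\ge12$ satisfy $2^m\ge2[F:K]$, and put $M=m^{5m}$. There are no $x_1,\dots,x_m\in K$ and $\alpha_1,\dots,\alpha_m\in F$ such that $h(x_{i+1})\ge Mh(x_i)$ for $i<m$ and, for all $i$,
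\[h(x_i)\ge M(1+h(\alpha_i)),\qquad n_v\log|x_i-\alpha_i|_v\le-48\,h(x_i).\]
\end{lem}
\begin{proof}
Suppose that there are. Let $D$ be large in terms of all the data. Put $d_i=\lfloor D/h(x_i)\rfloor$ and $N=\prod(d_i+1)$. Then
\[D/2\le d_ih(x_i)\le D,\qquad\sum d_i(1+h(\alpha_i))\le mD/M.\]
We ask that a polynomial $G$ over $K$, of degrees at most $d_i$, have index at least $m/6$ at $\alpha=(\alpha_i)$. The number of linear conditions is $(1+o(1))N(m/6)^m/m!<2^{-m}N$. Together with their conjugates, they number at most $N/2$. Each has
\[h_2\le\sum d_i(h(\alpha_i)+\log2)+\tfrac12\log N\le mD/M.\]
Hence there is a solution $G\ne0$ with $h_2(G)\le2mD/M$. The dependence on $K$ has been absorbed by the choice of $D$.

Since $M>6m(3m^3)^m$, Roth's lemma applies at $x=(x_i)$. It provides a divided derivative $G_1=\partial^kG/k!$ with $G_1(x)\ne0$, whose index at $\alpha$ is at least $m/6-1\ge m/12$. Let $|G|_w$ be the largest absolute value of a coefficient of $G$ at a place $w$. For every $w$,
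\[\log|G_1(x)|_w\le\log|G|_w+\sum_id_i\bigl(\log^+|x_i|_w+\gamma_w\log32\bigr).\]
At $w=v$ we expand $G_1$ around $\alpha$ instead. We have $\log^+|\alpha_i|_v\le\log^+|x_i|_v+\gamma_v\log2$, and each monomial $\prod(x_i-\alpha_i)^{l_i}$ that occurs has $\sum l_i/d_i\ge m/12$. So the same bound holds at $v$ with the additional term
\[-\frac{48}{n_v}\cdot\frac D2\cdot\frac m{12}=-\frac{2mD}{n_v}.\]
The product formula now gives $0\le2mD/M+mD+4mD/M-2mD$, which is false.
\end{proof}

\begin{prop}\label{prop:scales}
The number of integers $l\ge1$ such that $2^{l-1}J<\hh(P)\le2^lJ$ for some $P\in\Gamma_S$ is $O(s(r+1)^3\log^32s)$.
\end{prop}
\begin{proof}
Over an extension of degree at most $6$, the curve $E$ has an equation $y^2=x^3+a_4x+a_6$ with $h(a_4),h(a_6)\ll J$. We replace $K$ by this extension and $S$ by the set of places above it, and keep $\Gamma$ and $\Gamma_S$ as they were. This multiplies $s$ by at most $6$, and preserves the equality in (\ref{eq:basic}) on $\Gamma_S$. From now on, $x$ and $\Delta$ refer to the new equation. Then $h(\Delta)\ll J$, and $h(x(Q))=2\hh(Q)+O(J)$ on $E(\overline K)$ by \cite{Zi}.

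Every $P\in\Gamma_S$ has $n_v\lambda_v(P)\ge\hh(P)/s$ for some $v\in S$. Fix $v$, let $\mathcal X$ be the set of these $P$, and write $\Lambda=n_v\lambda_v$. By Lem.\ \ref{lem:local}, for distinct non-zero $Q,Q'\in E(\overline K)$,
\begin{equation}\label{eq:ultra}
\Lambda(Q)\ge-O(J),\qquad\min(\Lambda(Q),\Lambda(Q'))\le\Lambda(Q-Q')+O(J).
\end{equation}
If we decompose $\hh(Q)$ over the places of $K(Q)$, the negative terms add up to $O(J)$. Hence
\begin{equation}\label{eq:liou}
\Lambda(Q)\ll[K(Q):K]\,(\hh(Q)+J).
\end{equation}

Choose a prime $\ell$ with $20\sqrt s\le\ell\le40\sqrt s$. Let $F$ be the field generated over $K$ by all points $U$ with $\ell U\in\Gamma$. Then $[F:K]\le\ell^4\cdot\ell^{2(r+2)}$. Put
\[m=\lceil(2r+8)\log_2\ell\rceil+1,\qquad M=m^{5m},\qquad M_1=C_1\ell^6M,\]
where $C_1$ is a large absolute constant. We claim that $\mathcal X$ contains no sequence $P_0,\dots,P_{m+r+2}$ with $\hh(P_0)>J$ and $\hh(P_i)\ge M_1\hh(P_{i-1})$.

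Suppose that it does. The space $\Gamma/\ell\Gamma$ has dimension at most $r+2$. So, for at least $m$ indices $i\ge1$, the class of $P_i$ is in the span of the classes of its predecessors. Take such an $i$, and write $P=P_i$, $h'=\hh(P_{i-1})$ and
\[P+R=\ell Q,\qquad Q\in\Gamma,\qquad R=\sum_{l<i}b_lP_l,\qquad1\le b_l\le\ell.\]
The last term of $R$ dominates the others. Hence $R\ne O$ and $\hh(R)\le4\ell^2h'$. Since $J\le h'\le\hh(P)/M_1$, it follows that
\begin{equation}\label{eq:hx}
\hh(P)/\ell^2\le h(x(Q))\le4\hh(P)/\ell^2.
\end{equation}

The $\ell^2$ points $U$ with $\ell U=R$ lie in $E(F)$. They are non-zero, have degree at most $\ell^2$ over $K$, and have $\hh(U)\le4h'$. In particular $U\ne\pm Q$. Each satisfies $\ell(Q-U)=P$, so that (\ref{eq:dist}) gives
\[\sum_U\Lambda(Q-U)\ge\hh(P)/s-O(\ell^2J).\]
Two such points differ by an $\ell$-torsion point. By (\ref{eq:ultra}) and (\ref{eq:liou}), every term of the sum but the largest is thus $O(\ell^2J)$. We fix the $U$ that gives the largest term, and obtain
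\[\Lambda(Q-U)\ge\hh(P)/s-O(\ell^4J).\]

By (\ref{eq:liou}), $\Lambda(U)\ll\ell^2h'$. As $\Lambda(Q-U)$ is much larger than this, (\ref{eq:ultra}) shows that $\Lambda(Q)\ll\ell^2h'$ as well. Now (\ref{eq:par}) and (\ref{eq:hx}) give
\[-n_v\log|x(Q)-x(U)|_v\ge\frac{\hh(P)}s-O(\ell^4h')\ge\frac{\hh(P)}{2s}\ge50\,h(x(Q)).\]
We also have $1+h(x(U))\ll h'$. By (\ref{eq:hx}) and the choice of $M_1$, the pairs $(x(Q),x(U))$ attached to our $m$ indices satisfy all the conditions in Lem.\ \ref{lem:roth}. This contradiction proves the claim.

Choosing points greedily, we deduce that the heights greater than $J$ of points of $\mathcal X$ lie in at most $m+r+2$ intervals of the form $[H,M_1H)$. Each of these meets $O(\log M_1)=O(m^2)$ dyadic intervals. There are $s$ choices of $v$, and $m\ll(r+1)\log2s$.
\end{proof}

\subsection{The main bound}
For $0\le t<1$, put $\phi=\frac12\sqrt{(1+t)(3-t)}$ and
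\begin{equation}\label{eq:beta}
\beta(t)=\frac{1+\phi}{2\phi}\log\frac{1+\phi}{2\phi}-\frac{1-\phi}{2\phi}\log\frac{1-\phi}{2\phi};
\end{equation}
set $\beta(1)=0$. The function $\beta$ is continuous and decreasing. By \cite{KL}, a set of unit vectors in $\R^r$ with inner products at most $(1-t)/2$ has at most $e^{(\beta(t)+o(1))r}$ elements, uniformly in $t$.

\begin{thm}\label{thm:main}
For every $\epsilon>0$ there is a constant $C_\epsilon$ with the following property. Let $E$ be an elliptic curve over a number field $K$ of degree $d$, given by an integral Weierstrass equation. Let $S$ be a set of $s$ places, containing the infinite places and the primes dividing the discriminant. Let $\Gamma\subset E(K)$ be a subgroup of rank $r$. Then
\begin{equation}\label{eq:main1}
\#(\Gamma\cap E(K,S))\le C_\epsilon^s\,e^{(\beta_0+\epsilon)r},\qquad\beta_0=\tfrac12\log(2e/\pi).
\end{equation}
Moreover, for all $t\in[0,1]$ and $h_0>0$,
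\begin{equation}\label{eq:main2}
\#\{P\in\Gamma\cap E(K,S):\hh(P)\le h_0\}\le C_\epsilon^s\,e^{tdh_0+(\min(\beta(t),\beta_0)+\epsilon)r}.
\end{equation}
\end{thm}
\begin{proof}
We may assume that $\epsilon$ is small, and it is enough to prove both bounds with $\epsilon$ replaced in the exponent by a quantity that tends to $0$ with $\epsilon$. Choose $k$ as in Lem.\ \ref{lem:sumset}, and let $h_1$ be as in Prop.\ \ref{prop:slice}. Part (a) of that proposition disposes of the points with $\hh\le h_1$.

We have $h_1\ge J/100$. By Prop.\ \ref{prop:scales}, the remaining heights are covered by
\[O\bigl(\epsilon^{-1}s(r+1)^3\log^32s\bigr)\le O_\epsilon(1)^se^{\epsilon r}\]
windows $(e^{-\epsilon}h,h]$ with $h\ge h_1$. Each window has $O_\epsilon(1)^s$ slices, and each slice contains $O_\epsilon(e^{(\beta_0+16\epsilon)r})$ points of $\Gamma$, by Lem.\ \ref{lem:sumset}. This proves (\ref{eq:main1}).

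For (\ref{eq:main2}) we may now assume that $\beta(t)<\beta_0$. Since $\beta(0)>\beta_0$, this bounds $t$ below by a positive absolute constant. We need only windows with $h\le h_0$. Apply Prop.\ \ref{prop:slice}(c) with $T=(t-\epsilon)h$. Each slice is cut into $O_\epsilon(1)^se^{tdh_0}$ pieces, in which distinct points satisfy $\hh(P-Q)\ge(1+t-5\epsilon)h$. The cosine of the angle between them is then at most $(1-t)/2+O(\epsilon)$. We conclude by \cite{KL} and the uniform continuity of $\beta$.
\end{proof}

\begin{Rem}
In \cite{HV}, the extra repulsion for $t>0$ comes from an auxiliary prime outside $S$, and finding that prime costs the factor $s^d$ in (\ref{eq:HV}). We have used the infinite places for the same purpose.
\end{Rem}

\subsection{Many places}\label{subs:places}
When $s$ is much larger than $r$, we cannot afford to slice at every place. At the places that we leave alone, a local height may be negative. It is, however, almost non-negative on average.

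\begin{lem}\label{lem:average}
For distinct points $P_1,\dots,P_N\in E(K_v)$,
\[\sum_{a\ne b}\lambda_v(P_a-P_b)\ge-O\bigl(N(J_v+\gamma_v\log2N)\bigr).\]
\end{lem}
\begin{proof}
If $v$ is finite, then $i_v\ge0$ and $\sum_{a,b}B_2(\theta_v(P_a)-\theta_v(P_b))\ge0$, so the sum is at least $-NJ_v/12$. If $v$ is infinite, this is Elkies's inequality. In the explicit form of Hindry and Silverman, it bounds the sum below by $-\frac12N\log N-\frac1{12}NJ_v-\frac{16}5N$; see \cite{BP}.
\end{proof}

\begin{thm}\label{thm:places}
Let $K$, $E$, $S$ and $\Gamma$ be as in Thm.\ \ref{thm:main}. Then
\[\#(\Gamma\cap E(K,S))\le C^{r+1}s^4\Bigl(1+\frac s{r+1}\Bigr)^{r/2},\]
where $C$ is an absolute constant.
\end{thm}
\begin{proof}
Put $\psi_v(P)=i_v(P)+J_v+\gamma_v$. We first cut each $E(K_v)$ into $O(1)$ cells such that distinct points of a cell satisfy
\begin{equation}\label{eq:cell}
\lambda_v(P-Q)\ge\tfrac1{20}\min(\psi_v(P),\psi_v(Q)).
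\end{equation}
Confine $\theta_v$ to an arc of length $\frac1{100}$, so that $\lambda_v(P-Q)\ge i_v(P-Q)+J_v/13-c\gamma_v$. By (\ref{eq:loc2}), this gives (\ref{eq:cell}) if $v$ is finite or if $J_v$ exceeds an absolute constant. In the remaining case, we also apply Lem.\ \ref{lem:cut}, with $a=0$ and $T=2c+2$. Taking the mean of its conclusion and (\ref{eq:loc2}), we get $i_v(P-Q)\ge\frac12\min(i_v(P),i_v(Q))+c+\frac12$. Again (\ref{eq:cell}) follows.

Let $h=2^lJ$ with $l\ge0$. Let $X$ be the set of points of $\Gamma_S$ with $h/2<\hh\le h$ if $l\ge1$, and with $\hh\le h$ if $l=0$. For $P\in X$, the sum $\sum_{v\in S}n_v\psi_v(P)$ is at least $J$. It is also $\gg\hh(P)$, by (\ref{eq:basic}) and (\ref{eq:loc1}). Hence it is at least $c_1h$, for an absolute $c_1\in(0,1]$.

Let $k=\min(s,r+1)$ and $b=c_1hk/(2s)$. Split $S$ into at most $2s/k$ blocks of at most $k$ places. For each $P\in X$ there is a block $S'$ with $\sum_{v\in S'}n_v\psi_v(P)\ge b$. We can then choose integers $m_v$, $v\in S'$, such that
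\[0\le m_v\le2kn_v\psi_v(P)/b,\qquad\sum_{v\in S'}m_v=k.\]
We sort the points of $X$ according to $S'$, the $m_v$, and the cells that contain them at the places of $S'$. There are at most $s\cdot O(1)^k$ classes. By (\ref{eq:cell}), distinct points of one class satisfy
\[\sum_{v\in S'}n_v\lambda_v(P-Q)\ge\frac1{20}\sum_{v\in S'}\frac{m_vb}{2k}=\frac b{40}.\]

The ball of radius $\sqrt h$ in $\R^r$ can be covered by $O(1)^r(s/k)^{r/2}$ sets of diameter $\sqrt{b/80}$. Suppose that $N\ge2$ points of one class lie in one of these sets. We sum (\ref{eq:basic}) over their differences, and use Lem.\ \ref{lem:average} at the places of $S$ outside $S'$. This gives
\[N(N-1)\frac b{80}\ge N(N-1)\frac b{40}-O\bigl(N(J+\log2N)\bigr).\]
Since $b\gg J/s$ and $J\ge1$, we get $N\ll s\log2N$, and so $N\ll s\log2s$. Therefore
\[\#X\le O(1)^{r+1}s^2(\log2s)(s/k)^{r/2}.\]
By Prop.\ \ref{prop:scales}, the set $X$ is non-empty for only $O(s(r+1)^3\log^32s)$ values of $l$. As $s/k\le1+s/(r+1)$, the theorem follows.
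\end{proof}

\begin{Rem}
In particular $\#E(K,S)\le(Cs)^{r/2+4}$, with another absolute $C$. Since $1+x\le\epsilon^{-1}e^{\epsilon x}$ for $0<\epsilon\le1$, we also get $\#E(K,S)\le C_\epsilon^{r+1}e^{\epsilon s}$.

A power of $s$ cannot be avoided. Fix a curve over $\Q$ of rank $r\ge1$. It has $\asymp H^{r/2}$ points of height at most $H$, and each denominator has $O(H)$ prime factors. If we put all these primes into $S$, we obtain $\#E(\Q,S)\gg s^{r/(r+2)}$.
\end{Rem}

\section{Discriminants and conductors}\label{sec:Q}
We now take $K=\Q$, and combine our bounds with known estimates for the rank, as is done in \cite{HV}. Let $\omega(\Delta)$ be the number of primes dividing $\Delta$.

\begin{cor}\label{cor:disc}
An elliptic curve over $\Q$ of rank $r$, given by an integral Weierstrass equation of discriminant $\Delta$, has at most $(C(1+\omega(\Delta)))^{r/2+4}$ integral points. Their number is also $O(|\Delta|^{0.1102})$.
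\end{cor}
\begin{proof}
We take $s=1+\omega(\Delta)$. The first statement follows from Thm.\ \ref{thm:places}. By \cite{BSTTTZ}, the $2$-torsion in the class group of a cubic field of discriminant $D$ has order $O_\epsilon(|D|^{0.2784\ldots+\epsilon})$. A $2$-descent (\cite{BK}, Prop.\ 7.1; see the proof of \cite{HV}, Cor.\ 3.12) then gives $2^r\ll|\Delta|^{0.2785}$. Apply (\ref{eq:main1}). We have $C_\epsilon^s=|\Delta|^{o(1)}$ and $0.2785\,\beta_0/\log2<0.1102$.
\end{proof}

\begin{cor}\label{cor:cond}
The number of elliptic curves over $\Q$ of conductor $N$ is $O(N^{0.1595})$.
\end{cor}
\begin{proof}
Let $S$ consist of $\infty$ and the primes dividing $6N$. By \cite{BS} (see \cite{HV}, Lem.\ 4.4), the number in question is at most $O(1)^s\max_D\#E_D(\Q,S)$. Here $E_D$ is the curve $y^2=x^3+D$, and $D$ runs over the sixth-power-free integers composed of primes in $S$. By \cite{HV}, Lem.\ 4.1, the rank of $E_D$ is at most $O(s)+2\log_3h_3$, where $h_3$ is the order of the $3$-torsion of the class group of $\Q(\sqrt D)$.

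That field has discriminant $O(N)$, and so $h_3\ll N^{0.3194}$ by the theorem of Chan and Koymans \cite{CK}. Apply (\ref{eq:main1}), and note that $2\cdot0.3194\,\beta_0/\log3<0.1595$.
\end{proof}

With $\beta(0)$ in place of $\beta_0$, the two exponents are $0.1117\dotsc$ (as in \cite{BSTTTZ}) and $0.1617\dotsc$.

\section{The rank: beyond $\beta_0$}\label{sec:beyond}
It is natural to ask whether $\#E(K,S)\le C_\epsilon^se^{\epsilon r}$ for all $K$, $E$ and $S$. We have neither proved nor disproved this. In the proof of (\ref{eq:main1}), every step other than Prop.\ \ref{prop:pack} loses only a factor of this size. Thus any smaller exponent for the average number of near contacts in a sphere packing can be put directly in place of $\beta_0$. The recent exponential improvement on the Cohn--Elkies density bound \cite{Zu} suggests that $\beta_0$ is not the last word.

Packing arguments alone may well be unable to reach the exponent $0$. The minimal vectors of any lattice have the property in Prop.\ \ref{prop:slice}(b), and it appears to be open whether a lattice can have exponentially many of them (see \cite{BHLS}).

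\end{document}
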